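\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\Ho{\mathcal H}
\def\Oo{\mathcal O}
\def\Rep{{\rm Rep}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\id{{\rm id}}
\def\wt{{\rm wt}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\title{\textbf{\textsc{fibre functors on quantum groups of higher rank}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a unitary tensor functor on the representation category of a
$q$-deformed compact simple Lie group of rank at least two, $0<q<1$, either
preserves quantum dimensions or factors through a proper Levi subgroup.
Outside a discrete set of values of $q$, every unitary fibre functor, of any
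dimension, therefore comes from a Levi subgroup of type
$A_1\times\cdots\times A_1$. Exceptions do exist: from systems of $N^2$
equiangular lines in $\C^N$ with a symmetry of order three, we construct
compact quantum groups of Kac type with the fusion rules of $SU(3)$, whose
duals have property (T).
\end{abstract}

\section{Introduction}

Hopf algebras of very different sizes may have the same corepresentation
theory. In this paper we study this phenomenon for the Drinfeld-Jimbo
deformations of compact Lie groups.

Bichon \cite{Bi1} showed that the universal cosovereign Hopf algebra of a
normalized matrix of any size $n\geq 2$ has the same monoidal category of
comodules as that of a $2\times 2$ matrix. In other words, this free analogue
of $\Rep\, GL(2)$ has fibre functors of every dimension. The same happens for
quantum $SL(2)$, whose fibre functors are given by bilinear forms \cite{Bi2}.
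In both cases the unitary fibre functors were classified by Bichon, De Rijdt
and Vaes \cite{BDV}.

Much less is known in higher rank, already for $SU_q(3)$. Neshveyev and
Yamashita \cite{NY2} proved that for $q\neq 1$ the unitary fibre functors
\textsl{of classical dimension} factor through the maximal torus. Examples of
larger dimension are obtained from Gurevich's glueing of Hecke symmetries
\cite{Gu}, which amounts to restricting to a Levi subgroup and using bilinear
forms on its factors of rank one. The question is whether there is anything
else. We show that all other examples involve a block of Kac type, that such
blocks are confined to a discrete set of values of $q$, and that they exist.

\medskip

The following notation and terminology will be used throughout.

\noindent
$\bullet$ $K$ is a compact connected Lie group, with maximal torus $T$ and set
of simple roots $\Pi$. We fix a Weyl invariant scalar product on the weights
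and a number $0<q<1$, and $K_q$ is the corresponding compact quantum group
\cite{NT}. We put $[n]=(q^{-n}-q^n)/(q^{-1}-q)$.

\noindent
$\bullet$ For $J\subset\Pi$, the Levi subgroup of $K_q$ containing $T$ and
having $J$ as its simple roots is denoted by $K_{q,J}$. A simple root is
\textsl{isolated} if it is orthogonal to all the other ones.

\noindent
$\bullet$ $\D$ is a $C^*$-tensor category with simple unit, direct sums and
subobjects. The intrinsic dimension of a dualizable object is denoted by $d$.
In $\Rep\,K_q$ this is the quantum dimension $\dim_q$, and for Hilbert spaces
it is the usual one. A unitary tensor functor to Hilbert spaces is a
\textsl{unitary fibre functor}. By Tannaka-Krein duality, these give the
compact quantum groups monoidally equivalent to $K_q$.

\noindent
$\bullet$ A unitary tensor functor $F:\Rep\,K_q\to\D$ is \textsl{induced from}
$J$ if it is unitarily isomorphic to the restriction to $K_{q,J}$ followed by a
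unitary tensor functor $\Rep\,K_{q,J}\to\D$. It is \textsl{cuspidal} if this
only happens for $J=\Pi$. Taking $J$ minimal, we see that every $F$ is induced
from a cuspidal functor.

\noindent
$\bullet$ We call $q$ \textsl{exceptional} if, for some connected
$J\subset\Pi$ with $|J|\geq2$, the simple $K_{q,J}$-module whose highest weight
is the highest root of $J$ has integral quantum dimension. Each interval
$[\epsilon,1)$ contains only finitely many exceptional values.

\medskip

Here is the main result.

\begin{theo}
Let $F:\Rep\,K_q\to\D$ be a unitary tensor functor.

\noindent
a) Assume that $F$ is cuspidal. Then $d(F(Y))=\dim_q Y$ for every simple module
$Y$ whose highest weight is orthogonal to the isolated simple roots.

\noindent
b) Assume that $K$ is simple, of rank at least $2$. Then either $F$ preserves
the dimensions of all objects, or $F$ is induced from a proper subset of $\Pi$,
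and not both.

\noindent
c) Assume that $q$ is not exceptional. Then every unitary fibre functor on
$\Rep\,K_q$ is induced from a set of pairwise orthogonal simple roots.
\end{theo}

Part b) is false in rank one: the non-Kac free orthogonal quantum groups of
size at least $3$ are counterexamples. It is an analogue of the theorem of Nevo
and Zimmer \cite{NZ}, by which a stationary measure for a simple Lie group of
higher rank is either invariant or has a flag manifold as a factor (see
\cite{BH} for actions on von Neumann algebras). Their theorem is not used, but
we borrow its strategy, with the Drinfeld double of $K_q$ in the role of the
Lie group: one chooses a state which is invariant under the amenable part of
the group, and one takes limits along a wall of the Weyl chamber. The passage
from functors to actions is provided by Neshveyev and Yamashita \cite{NY1}.

\medskip

Our second result shows that the hypothesis on $q$ in c) cannot be removed.
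Recall \cite{Za,Ap} that a unit vector $\psi\in\ell^2(\Z/N)$ is a
\textsl{SIC fiducial vector} if
$$\Big|\sum_t\overline{\psi(t)}\,\psi(t+m)\,e^{2\pi i jt/N}\Big|^2=\frac1{N+1}
\qquad\text{for all }(m,j)\neq(0,0)\text{ in }(\Z/N)^2.$$
This means that its Heisenberg orbit consists of $N^2$ equiangular lines.

\begin{theo}
Let $N>3$ be prime to $3$, and let $k\in\Z/N$ satisfy $1+k+k^2=0$. Assume that
there is a SIC fiducial vector with $\psi(kt)=\psi(t)$ for all $t$. Let
$q+q^{-1}=\sqrt{N+1}$. Then $SU_q(3)$ is monoidally equivalent to a compact
quantum group of Kac type, whose fundamental representation has dimension $N$
and whose dual has property (T). The assumption holds for $N=7$, with
$q=\sqrt2-1$.
\end{theo}

To our knowledge these are the first cuspidal unitary fibre functors in type
$A_n$, $n\geq 2$. The closest earlier examples are Jaeger's Higman-Sims spin
model, which is of type $B_2$ \cite{Ku2}, and the constructions from triangle
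presentations. The latter give quantum groups with property (T) but with other
fusion rules \cite{VV}, and fibre functors in positive characteristic
\cite{Jn}. We do not classify the cuspidal functors of Kac type. As Section 7
shows, such a classification would have to include the above fiducial vectors.

\medskip

The plan is the following. Section 2 contains an estimate on the matrix
coefficients of $K_q$. In Section 3 we attach to $F$ an algebra and an
invariant state, and in Section 4 we take limits along a wall. Theorem 1.1 is
proved in Section 5, and is applied in Section 6 to the quantum groups having
the fusion rules of $SU(n)$. Section 7, which can be read independently,
contains the proof of Theorem 1.2.

\section{Asymptotics of matrix coefficients}

We begin with conventions and standard facts, for which we refer to \cite{NT}.
A module is a finite-dimensional Hilbert space graded by the characters of $T$,
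with an action of the usual generators $E_i,F_i,K_i$, where
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i\ ,\quad
\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i\ ,\quad E_i^*=F_iK_i.$$
The simple module of highest weight $\lambda$ is $V_\lambda$. The letters
$a,b,c,d$ stand for elements of orthonormal bases of weight vectors. The
\textsl{depth} of $a\in V_\lambda$ is the height of $\lambda-\wt a$.

Let $H=\Oo(K_q)$ be the Hopf $*$-algebra spanned by the matrix coefficients
$u_{ab}$, with $u_{ab}u_{cd}=u_{a\otimes c,b\otimes d}$. It is endowed with its
universal $C^*$-norm and its Haar state $h$. Put $Q_b=q^{-(2\rho,\wt b)}$,
where $2\rho$ is the sum of the positive roots. For a simple module $V$ we have
\begin{equation}\label{schur}
h(u_{ab}u_{cd}^*)=\delta_{ac}\delta_{bd}\,\frac{Q_b}{\dim_qV}\ ,\qquad
\sum_aQ_a\,u_{ab}u_{ad}^*=\delta_{bd}Q_b.
\end{equation}
The braiding $\sigma:V\otimes X\to X\otimes V$ is given by
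\begin{equation}\label{braid}
\sigma(a\otimes c)=q^{-(\wt a,\wt c)}\,\Theta(c\otimes a)\ ,\qquad
\Theta=1+\sum_{\beta>0}\Theta_\beta\ ,
\end{equation}
where $\Theta_\beta\in U^-_{-\beta}\otimes U^+_\beta$, the algebras $U^-$ and
$U^+$ being generated by the $F_i$ and the $E_i$ respectively. The operator
$\sigma^*\sigma$ acts on $V_\kappa\subset V_\lambda\otimes V_\nu$ by the scalar
$q^{C(\lambda)+C(\nu)-C(\kappa)}$, where $C(\kappa)=(\kappa,\kappa+2\rho)$.

Let $r_J:H\to\Oo(K_{q,J})$ be the restriction map and let $\mathfrak a_J$ be its
kernel. The following lemma is known (compare \cite{To}).

\begin{lemm}
A closed quantum subgroup of $K_q$ containing $T$ is one of the $K_{q,J}$.
\end{lemm}

\noindent
\textbf{Proof}. By Soibelman's theorem \cite{LS}, the irreducible
$*$-representations of $H$ are the $\pi_w\otimes\pi_t$, with $t\in T$ and $w$ in
the Weyl group. Here $\pi_t$ is evaluation at $t$,
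$\pi_w=\pi_{i_1}\otimes\cdots\otimes\pi_{i_l}$ for a reduced word of $w$, and
$\pi_i$ comes from the $i$-th copy of quantum $SU(2)$ and satisfies
$\ker\pi_i\subset\ker\varepsilon$. (The theorem passes from simply connected
groups to all connected ones, by taking a product with a torus and then the
invariants of a finite central subgroup.)

Let $\mathfrak a$ be the ideal of the subgroup, and let $J$ be the set of simple
roots $\alpha_i$ with $\pi_i(\mathfrak a)=0$. The representations vanishing on
$\mathfrak a$ include the $\pi_t$ and are stable under tensor products. Also
$\ker\pi_w\subset\ker\pi_{i_j}$ for every $j$. Hence $\pi_w\otimes\pi_t$
vanishes on $\mathfrak a$ if and only if $w$ lies in the Weyl group of $J$. The
same is true for $\mathfrak a_J$. Since $H/\mathfrak a$ and $H/\mathfrak a_J$
are separated by their irreducible $*$-representations, we get
$\mathfrak a=\mathfrak a_J$. $\square$

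\begin{prop}
Let $\lambda$ be a dominant weight, and let $J$ be the set of simple roots
orthogonal to $\lambda$.

\noindent
a) As a right ideal, $\mathfrak a_J$ is generated by the coefficients $u_{cd}$,
of all modules, such that $(\lambda,\wt c)\neq(\lambda,\wt d)$.

\noindent
b) Let $f\in\mathfrak a_J$ and $D\geq0$. Then $\|u_{ab}f\|\to0$ as $n\to\infty$,
uniformly for $a,b\in V_{n\lambda}$ of depth at most $D$.
\end{prop}

\noindent
\textbf{Proof}. a) We grade the algebra $H$ by
$\deg u_{cd}=(\lambda,\wt c-\wt d)$. The right ideal in question is
$\mathfrak a=\sum_{m\neq0}H_mH$. It is two-sided, since $H_0H_m\subset H_m$ and
$H_lH\subset\mathfrak a$ for $l\neq0$. It is then a Hopf $*$-ideal, and it is
contained in $\mathfrak a_{J'}$ exactly when $J'\subset J$. By Lemma 2.1 it is
equal to $\mathfrak a_J$.

\noindent
b) By a) we can take $f=u_{cd}$, with $c,d$ in a module $X$ and
$(\lambda,\wt c)\neq(\lambda,\wt d)$. Put $V=V_{n\lambda}$. The simple summands
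of $V\otimes X$ have the form $V_{n\lambda+\mu}$, with $\mu$ a weight of $X$.
Let $P'_k$ be the projection onto the sum of those with $(\lambda,\mu)=k$. Let
$P_k$ be the projection onto the sum of the $V\otimes X_\mu$ with
$(\lambda,\mu)=k$. The index $k$ runs over a finite set independent of $n$.

The $E_i$ are bounded on vectors of bounded depth, uniformly in $n$. Indeed, put
$q_i=q^{(\alpha_i,\alpha_i)/2}$. On the vector of weight $j$ in the simple
$U_{q_i}(\mathfrak{sl}_2)$-module of highest weight $j+2s$ we have
$$E_i^*E_i=q_i^{j+2}\,[s]_{q_i}[j+s+1]_{q_i}\leq
\frac{q_i^{2-s}[s]_{q_i}}{1-q_i^2}\ ,$$
and $s$ is at most the depth. Hence the unipotent operator $\Theta$ and its
inverse are uniformly bounded on the span of the $c\otimes a$ with $a$ of
bounded depth.

Fix $\gamma$, and consider the subspace of weight $n\lambda+\gamma$ in
$V\otimes X$. It only involves vectors of $V$ of bounded depth, and it is stable
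under $P_k$, $P'_k$ and $\sigma^*\sigma$. By (\ref{braid}), and by the formula
for the eigenvalues of $\sigma^*\sigma$, we have on this subspace
$$\sum_kq^{-2nk}P_k\ \asymp\ \sigma^*\sigma\ \asymp\ \sum_kq^{-2nk}P'_k\ ,$$
where $\asymp$ means operator inequalities in both directions, with constants
independent of $n$. Evaluating on the range of $P_k$, we get
$\|P'_lP_k\|=O(q^{n(l-k)})$ for $l>k$. The inequalities between the inverse
operators give $\|P'_lP_k\|=O(q^{n(k-l)})$ for $l<k$.

Thus $a\otimes c$ and $b\otimes d$ are at distance $o(1)$ from the ranges of
two different projections $P'_k$. These ranges are orthogonal submodules, so
$u_{a\otimes c,b\otimes d}$ tends to $0$ in norm. $\square$

\section{The algebra of a tensor functor}

In this section and the next two, we fix a unitary tensor functor
$F:\Rep\,K_q\to\D$.

The duality theorem of Neshveyev and Yamashita (\cite{NY1}, Theorem 2.1)
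describes $F$ by a braided commutative Yetter-Drinfeld algebra. This is a dense
unital $*$-subalgebra $\A$ of a $C^*$-algebra, which is a left $H$-comodule
$*$-algebra, with coaction $\delta(x)=x_{(-1)}\otimes x_{(0)}$, and a left
$H$-module algebra. The maps $x\mapsto(u_{ab}\triangleright x)_{a,b}$ are
contractive $*$-homomorphisms, and
\begin{align}
&\delta(f\triangleright x)=f_{(1)}x_{(-1)}S(f_{(3)})\otimes
f_{(2)}\triangleright x_{(0)},\label{yd}\\
&yx=(y_{(-1)}\triangleright x)\,y_{(0)}\ ,\qquad
xy=y_{(0)}\,(S^{-1}(y_{(-1)})\triangleright x).\label{bc}
\end{align}
The morphisms from $F(X)$ to $F(Y)$ are identified with
$$\D(X,Y)=\{y\in\Hom_\C(X,Y)\otimes\A\ |\
(\id\otimes\delta)(y)=u^Y_{12}\,y_{13}\,(u^X_{12})^*\},$$
and $F$ is the inclusion of the scalar matrices. The morphism $y\otimes1_V$ is
the obvious matrix, while $1_V\otimes y=(u^V_{ab}\triangleright y)_{a,b}$. When
$F$ is a fibre functor, $\A$ is its Hopf-Galois object, with the
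Miyashita-Ulbrich action.

Since the unit of $\D$ is simple, the coinvariants of $\A$ are the scalars and
the isotypic components of $\A$ are finite-dimensional. The formula
$(h\otimes\id)\delta(x)=\omega(x)1$ defines a faithful state $\omega$. The
coaction of $\Oo(T)$ grades $\A$ by weights, and by (\ref{yd}) the action of
$u_{ab}$ adds $\wt a-\wt b$ to the weight. A subspace stable under the action
and the coaction will be called a \textsl{YD submodule}.

The forgetful functor corresponds to $H$ itself, with
$f\triangleright g=f_{(1)}gS(f_{(2)})$. The unital YD $*$-subalgebras of $H$ are
exactly the algebras $\Oo(K_q/L)$ of the closed quantum subgroups $L$, spanned
by the $u_{c\eta}$ with $\eta$ an $L$-invariant vector (\cite{To}, and
\cite{NY1}, Theorem 3.1).

\begin{prop}
There exists a $T$-invariant state $\varphi$ on $\A$ such that
$\varphi(f\triangleright x)=\varepsilon(f)\varphi(x)$ for all $f\in H$ and
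$x\in\A$. The space $I=\{x\ |\ \varphi(x^*x)=0\}$ is a graded two-sided
$*$-ideal, it is stable under the action of $H$, and it contains no non-zero
subcomodule. The action defines a $*$-representation $\pi$ of $H$ on the Hilbert
space completion $\Ho$ of $\A/I$.
\end{prop}

\noindent
\textbf{Proof}. The quantum group $K_q$ is coamenable \cite{Ba,NT}, so its dual
is amenable \cite{BT}. Thus the $\ell^\infty$-product of the algebras
$\End(V_\lambda)$ has a state $m$ with $(m\otimes\id)\hat\Delta=m(\cdot)1$. For
$x\in\A$, let $\varphi(x)$ be the value of $m$ on the bounded family of matrices
$(\omega(u^{V_\lambda}_{ab}\triangleright x))_{a,b}$. This state is
$H$-invariant. By (\ref{yd}) so are its translates under $T$, and we replace it
by their average.

For $x,y\in\A$ we have
$$\sum_a\varphi\big((u_{ab}\triangleright x)^*(u_{ad}\triangleright y)\big)
=\varphi(u_{bd}\triangleright(x^*y))=\delta_{bd}\,\varphi(x^*y).$$
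Hence the left ideal $I$ is stable under $H$, and the matrix $\pi(u)$ is an
isometry. Since $\pi(S(u))$ is its inverse, $\pi$ is a $*$-representation. By
(\ref{bc}) the ideal $I$ is two-sided. If $x\in I$, then $xx^*\in I$, so
$\varphi(xx^*)=0$ and $x^*\in I$. Finally, if $\delta(x)\in H\otimes I$, then
$\omega(x^*x)=(h\otimes\varphi)\delta(x^*x)=0$, and $x=0$. $\square$

\bigskip

We fix such a state, and write $\bar x$ for the class of $x$ in $\Ho$. For
$J\subset\Pi$, let $\Ho_J$ be the closed span of the weight vectors of $\Ho$
which are annihilated by $\pi(\mathfrak a_J)$ and have their weight in $\Z J$.
We put
$$\B_J=\{x\in\A\ |\ \bar x\in\Ho_J\}\ ,\qquad
\A_J=\{x\in\A\ |\ \delta(x)\in H\otimes\B_J\}.$$
Thus $\A_J$ is the largest subcomodule contained in $\B_J$.

\begin{lemm}
$\A_J$ is a unital YD $*$-subalgebra of $\A$.
\end{lemm}

\noindent
\textbf{Proof}. Since $\mathfrak a_J$ is a Hopf $*$-ideal and $I$ is a graded
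$*$-ideal, $\B_J$ is a unital $*$-subalgebra. It is stable under the action,
because $u_{ab}\in\mathfrak a_J$ when $\wt a-\wt b\notin\Z J$. Now apply
(\ref{yd}). $\square$

\section{Limits along a wall}

We now show that the algebras $\A_J$ detect the lack of invariance of $\varphi$
under the Levi subgroups.

The map $\Phi=(\id\otimes\varphi)\delta:\A\to\Oo(K_q/T)$ commutes with the
coactions and, by (\ref{yd}), with the actions. We say that $\varphi$ is
\textsl{$J$-invariant} on a subcomodule $M$ if
$\Phi(M)\subset\Oo(K_q/K_{q,J})$. Equivalently,
$(r_J\otimes\varphi)\delta(x)=\varphi(x)1$ for all $x\in M$.

\begin{prop}
Let $M\subset\A$ be a YD submodule containing $1$, and let $J\subset\Pi$. If
$M\cap\A_J=\C1$, then $\varphi$ is $J$-invariant on $M$.
\end{prop}

The proof requires two lemmas. Choose a dominant weight $\lambda$ which is
orthogonal to the elements of $J$ and to no other simple root. Let $v$ be a
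highest weight unit vector of $V=V_{n\lambda}$, and put $z_n=u_{vv}\in H$. For
$b\in V$ put
$$p_b=h(u_{vb}u_{vb}^*)=Q_b/\dim_qV.$$
If $\wt b=n\lambda-\beta$, then $p_b=q^{(2\rho,\beta)}p_v$. The multiplicity of
this weight is bounded by Kostant's partition function, which grows polynomially
in $\beta$. Therefore
\begin{equation}\label{tail}
\inf_np_v>0\ ,\qquad
\lim_{D\to\infty}\ \sup_n\sum_{{\rm depth}(b)>D}\sqrt{p_b}=0,
\end{equation}
and the number of basis vectors of depth at most $D$ is bounded in $n$.

\begin{lemm}
Let $x\in\A$ have its weight in $\Z J$, and let $g\in H$. The sequence
$$y_n(g)=(h(g\,\cdot)\otimes\id)\,\delta(z_n\triangleright x)$$
is bounded in a finite-dimensional subspace of $\A$, and its limit points belong
to $\A_J$.
\end{lemm}

\noindent
\textbf{Proof}. The functionals $h(g\,\cdot)$ are exactly those which vanish on
all but finitely many Peter-Weyl components of $H$. Since
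$\|z_n\triangleright x\|\leq\|x\|$, this gives the first assertion. It also
shows that for any functional $\ell$ on $H$ we have
$(\ell\otimes\id)\delta(y_n(g))=y_n(g')$, with $g'$ independent of $n$. So it is
enough to prove, for every $g$, that the distance from $\overline{y_n(g)}$ to
$\Ho_J$ tends to $0$.

We can assume that $x=x_c$ belongs to a family with
$\delta(x_c)=\sum_du_{cd}\otimes x_d$. By (\ref{yd}),
$$\overline{y_n(g)}=\sum_{a,b,d}h(g\,u_{va}u_{cd}u_{vb}^*)\
\pi(u_{ab})\,\bar x_d.$$
Right multiplication by $g^*$ is bounded on $L^2(h)$. Hence the scalar
coefficients are $O(\sqrt{p_ap_b})$, by the Cauchy-Schwarz inequality. In view
of (\ref{tail}) we only have to consider the terms where $a$ and $b$ have
bounded depth.

If $\wt d\notin\Z J$, then $u_{cd}\in\mathfrak a_J$, and the term tends to $0$
by Proposition 2.2. Assume now that $\wt d\in\Z J$. Write
$\bar x_d=\zeta'+\zeta''$, where $\zeta'$ is annihilated by
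$\pi(\mathfrak a_J)$ and $\zeta''$ lies in the closed span of
$\pi(\mathfrak a_J)\Ho$. This orthogonal decomposition commutes with $T$. So
$\zeta'\in\Ho_J$, and $\pi(u_{ab})\zeta'\in\Ho_J$. On the other hand
$\pi(u_{ab})\zeta''\to0$, by Proposition 2.2 again. $\square$

\bigskip

The second lemma only concerns $H$.

\begin{lemm}
Let $M'\subset\Oo(K_q/T)$ be a subcomodule containing $1$. Assume that for every
$f\in M'$ with weight in $\Z J$, there are scalars $t_n$ such that
$$h(g\,(z_n\triangleright f))-t_nh(g)\longrightarrow0\quad\text{for all }g\in H.$$
Then $M'\subset\Oo(K_q/K_{q,J})$.
\end{lemm}

\noindent
\textbf{Proof}. Assume the contrary. Then there is a module $X$, and a vector
$\eta$ in its zero weight space $X_0$, such that $\eta$ is not
$K_{q,J}$-invariant and $u_{c\eta}\in M'$ for all $c$.

We first replace $\eta$ by an operator. Let $Y=V_\mu$, with matrix of
coefficients $u$, and regard $\End(Y)$ as a module through
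$\xi\mapsto u\xi u^*$. Let $k_0$ be the minimum of $(\lambda,\cdot)$ on the
weights of $Y$, and let $p$ be the projection onto the weight spaces where it is
attained. So $pY$ is the simple $K_{q,J}$-module containing the lowest weight
vector $v_-$. Compression by $p$ defines a map
$$\Hom_{K_q}(X,\End(Y))\longrightarrow\Hom_{K_{q,J}}(X,\End(pY)).$$
The functional $\xi\mapsto\langle v_-,\xi v_-\rangle$ is the tensor product of a
highest and a lowest weight vector, so it generates the dual of $\End(Y)$. Hence
our map is injective. For $\mu$ far enough from the walls, both spaces have
dimension $\dim X_0$ by the classical tensor product rules, so the map is
bijective. For the same reason, every simple $K_{q,J}$-summand of $X$ having the
weight $0$ embeds in $\End(pY)$.

We conclude that some intertwiner $X\to\End(Y)$ sends $\eta$ to an operator
$\xi$ with $p\xi p\notin\C p$. This operator preserves the weight spaces, and
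the entries of $u\xi u^*$ belong to $M'$. Subtracting a scalar, we can assume
that $\xi v_-=0$.

Now consider the intertwiner $\tau=(\sigma^*)^{-1}:V\otimes Y\to Y\otimes V$. By
(\ref{braid}) we have $\tau^*(c\otimes v)=v\otimes\Lambda^nc$, where
$\Lambda c=q^{(\lambda,\wt c)}c$. Let $s$ be the row matrix $(u_{vb})_b$, and let
$Z$ be the matrix with entries $Z_{c,b\otimes d}=u_{vb}u_{cd}$. The rows
$c\otimes v$ of the identity $\tau\,u^{V\otimes Y}=u^{Y\otimes V}\tau$ read
$\Lambda^nZ=u\,(1\otimes s)\,\tau$. Also
$Z(1\otimes\xi)Z^*=z_n\triangleright(u\xi u^*)$, the action being applied to
each entry. Hence
$$(1\otimes s)\,\tau(1\otimes\xi)\tau^*\,(1\otimes s)^*
=u^*\Lambda^n\big(z_n\triangleright(u\xi u^*)\big)\Lambda^nu.$$
Let $\Gamma_n\in\End(Y)$ be obtained by applying $q^{-2nk_0}h$ to the entries of
this matrix. We compute it in two ways.

On the right hand side, $q^{-nk_0}\Lambda^n$ tends to $p$. The entries of
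$p(u\xi u^*)p$ belong to $M'$ and have their weights in $\Z J$. By the modular
property of $h$, the functionals $h(g_1\,\cdot\,g_2)$ have the form
$h(g\,\cdot)$. So the hypothesis gives scalar matrices $A_n$ with
$\Gamma_n-(\id\otimes h)(u^*A_nu)\to0$. Since $Y$ is simple,
$(\id\otimes h)(u^*A_nu)$ is a multiple of the identity. Therefore the distance
from $\Gamma_n$ to $\C1$ tends to $0$.

The left hand side gives, by (\ref{schur}),
$$\langle c,\Gamma_nd\rangle=q^{-2nk_0}\sum_bp_b\,
\big\langle\sigma^{-1}(c\otimes b),(1\otimes\xi)\,\sigma^{-1}(d\otimes b)
\big\rangle.$$
Here $\sigma^{-1}(c\otimes b)$ is the sum of $q^{(\wt b,\wt c)}b\otimes c$ and
of terms whose second factor has weight lower than that of $c$. Suppose that
$\xi$ vanishes on all the weight spaces lower than $Y_\nu$. Then the compression
of $\Gamma_n$ to $Y_\nu$ is
$$\Big(q^{-2nk_0}\sum_bp_b\,q^{2(\wt b,\nu)}\Big)\,\xi|_{Y_\nu}.$$
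In particular $\langle v_-,\Gamma_nv_-\rangle=0$, and hence $\Gamma_n\to0$. Now
take $\nu$ minimal among the weights of $pY$ with $\xi|_{Y_\nu}\neq0$. Every
lower weight of $Y$ is a weight of $pY$, so the formula applies. Its scalar
factor is at least $p_v$, and this contradicts (\ref{tail}). $\square$

\bigskip

\noindent
\textbf{Proof of Proposition 4.1}. Let $f\in\Phi(M)$ have its weight in $\Z J$,
and write $f=\Phi(x)$ with $x\in M$ of the same weight. The elements $y_n(g)$
belong to $M$. By Lemma 4.2 their limit points are scalars, so that
$\varphi(y_n(g))-\omega(y_n(g))\to0$. But
$$\varphi(y_n(g))=h(g\,(z_n\triangleright f))\ ,\qquad
\omega(y_n(g))=\omega(z_n\triangleright x)\,h(g).$$
Thus Lemma 4.3 applies to $M'=\Phi(M)$. $\square$

\section{Reduction to a Levi subgroup}

In this section we prove Theorem 1.1. Let us say that a subcomodule of $\A$ is
\textsl{neutral} if all its vectors of non-zero weight belong to $I$.

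\begin{prop}
If $\A$ has a neutral YD submodule $M\not\subset\C1$, then $F$ is not cuspidal.
\end{prop}

\noindent
\textbf{Proof}. Let $\B^0$ be the set of $x\in\A$ such that $\bar x$ has weight
$0$ and $\pi(f)\bar x=\varepsilon(f)\bar x$ for all $f\in H$. Let $\A^0$ be the
largest subcomodule contained in $\B^0$. As in Lemma 3.2, $\B^0$ is a unital
$*$-subalgebra and $\A^0$ is a unital YD $*$-subalgebra. We first show that
$\A^0\neq\C1$.

Since $M$ is neutral, $\pi(u_{ab})$ vanishes on its image in $\Ho$ when
$\wt a\neq\wt b$. By Proposition 2.2 a), with $\lambda$ regular, $H$ acts on the
closure of this image through $\Oo(T)$. So we have there
$\pi(u_{ab})=\delta_{ab}\theta_{\wt a}$, where $\theta$ is a unitary
representation of the character group of $T$.

Let $X$ be a non-trivial simple module occurring in $M$. The elements
$x=\sum_cc\otimes x_c$ of $\D(1,X)$ with all $x_c\in M$ form a non-zero
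finite-dimensional space $M_X$. By Proposition 3.1, the map $x\mapsto\bar x$
embeds $M_X$ in $X_0\otimes\Ho$. For a module $V$, let
$$t_V(x)=(\id\otimes{\rm Tr}(Q\,\cdot))\big(\sigma\,(1_V\otimes x)\big)$$
be the partial quantum trace over $V$ of
$\sigma(1_V\otimes x)\in\D(V,X\otimes V)$. The second identity in (\ref{schur})
shows that $t_V(x)\in M_X$. By (\ref{braid}), and because $\bar x$ lies in
$X_0\otimes\Ho$, we have
$$\overline{t_V(x)}=\sum_{b}Q_b\,\theta_{\wt b}\,\bar x.$$
Hence the operators $t_V$ on $M_X$ commute. Let $x$ be a common eigenvector.
Then all the functions $t\mapsto{\rm Tr}_V(q^{-2\rho}t)$ are constant on the
support, in $T$, of the spectral measure of $\bar x$ for $\theta$. These
functions separate the points of $T$. Indeed, a Weyl group element sending
$q^{-2\rho}t$ to $q^{-2\rho}t'$ fixes the positive part $q^{-2\rho}$, which is
regular.

Thus $\theta$ acts on all the $\bar x_c$ by one and the same unitary character.
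It follows that the subcomodule spanned by the $x_c^*x_d$ is contained in
$\B^0$, and so in $\A^0$. If $c$ has non-zero weight, then $x_c^*x_c$ is a
non-zero element of $I$, so it is not a scalar. This proves that $\A^0\neq\C1$.

By (\ref{bc}), the image of $\B^0$ in the GNS representation of $\varphi$ is
commutative. Let $\chi$ be a character of its norm closure. It is invariant
under $T$ and under $H$. Hence
$$\iota=(\id\otimes\chi)\delta:\A^0\longrightarrow\Oo(K_q/T)$$
is a unital $*$-homomorphism, commuting with the actions and the coactions. It
is injective, since $h\circ\iota=\omega$. Its image is therefore $\Oo(K_q/L)$,
for a proper closed quantum subgroup $L$ containing $T$. By Lemma 2.1 we have
$L=K_{q,J}$ with $J\neq\Pi$. The maps
$$\Hom_L(X,Y)\longrightarrow\D(X,Y)\ ,\qquad
\xi\longmapsto(\id\otimes\iota^{-1})\big(u^Y\xi\,(u^X)^*\big)$$
extend $F$, and they respect compositions, adjoints and tensor products. Every
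$L$-module is a direct summand of a $K_q$-module, so they define a unitary tensor
functor on $\Rep\,L$ through which $F$ factors. $\square$

\bigskip

The next proof is the place where the rank plays a role.

\begin{prop}
Assume that $F$ is cuspidal. If the simple root $\alpha$ is not isolated, then
$\varphi$ is $\{\alpha\}$-invariant on $\A$.
\end{prop}

\noindent
\textbf{Proof}. Assume the contrary. By Proposition 4.1, the YD $*$-subalgebra
$M=\A_{\{\alpha\}}$ is different from $\C1$. Let $\beta\neq\alpha$ be a simple
root with $(\alpha,\beta)\neq0$.

Since $\Z\alpha\cap\Z\beta=0$, the YD submodule $M\cap\A_{\{\beta\}}$ is
neutral. By Proposition 5.1 it is $\C1$. Applying Proposition 4.1 a second time,
we find that $\varphi$ is $\{\beta\}$-invariant on $M$.

Put $\delta'=(r_{\{\beta\}}\otimes\id)\delta$. For $x\in M\cap I$ we have
$(\id\otimes\varphi)(\delta'(x)^*\delta'(x))=\varphi(x^*x)1=0$, and hence
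$\delta'(x)\in\Oo(K_{q,\{\beta\}})\otimes I$. So $M/(M\cap I)$ is a comodule
over $\Oo(K_{q,\{\beta\}})$, and its set of weights is stable under the
reflection $s_\beta$. This set is contained in $\Z\alpha$, and
$s_\beta(\alpha)$ is not proportional to $\alpha$. So the only weight is $0$,
which means that $M$ is neutral. This contradicts Proposition 5.1. $\square$

\bigskip

\noindent
\textbf{Proof of Theorem 1.1}. a) Let $y\in\D(Y,Y)$, and put
$\xi=(\id\otimes\varphi)(y)$. This operator commutes with $T$. By Proposition
5.2 it commutes with $E_i$ and $F_i$ when $\alpha_i$ is not isolated. The
remaining $E_i$ and $F_i$ act on $Y$ by zero. So $\xi$ is a scalar.

Let $(R,\bar R)$ be a standard solution of the conjugate equations for $Y$ in
$\Rep\,K_q$. The morphisms $R^*(1\otimes y)R$ and $\bar R^*(y\otimes1)\bar R$
belong to $\D(1,1)=\C$, so they can be computed by applying $\varphi$. Since
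$\varphi$ is $H$-invariant, we get
$$R^*(1\otimes y)R=R^*(1\otimes\xi)R=\xi\dim_qY=\bar R^*(y\otimes1)\bar R.$$
The equality of these two functionals of $y$ characterizes the standard
solutions (\cite{NT}, Section 2.2). So $(R,\bar R)$ remains standard in $\D$,
and $d(F(Y))=\dim_qY$.

\noindent
b) The alternative follows from a). To see that the two cases exclude each
other, let $J\neq\Pi$, and let $2\rho_J$ be the sum of the positive roots of
$K_{q,J}$. The element $q^{2\rho_J-2\rho}$ acts by a scalar $c_Z$ on each simple
$K_{q,J}$-summand $Z$ of the adjoint module $Y$, and these scalars are not all
$1$. Hence
$$\dim_qY=\sum_Z\frac{c_Z+c_Z^{-1}}2\,d(Z)>\sum_Zd(Z).$$
A unitary tensor functor cannot increase dimensions, so a functor induced from
$J$ lowers the dimension of $Y$.

\noindent
c) The functor is induced from a cuspidal unitary fibre functor on some
$\Rep\,K_{q,J}$. Suppose that $J$ has a connected component with at least two
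elements, and let $Y$ be the simple $K_{q,J}$-module given by its highest root.
By a), applied to $K_{q,J}$, the quantum dimension of $Y$ is the dimension of a
Hilbert space. So $q$ is exceptional. $\square$

\section{Some applications}

A compact quantum group is of Kac type exactly when its quantum dimensions agree
with the usual ones. Also, a factorization of its fibre functor through
$\Rep\,K_{q,J}$ defines a closed quantum subgroup. So Theorem 1.1 has the
following consequence.

\begin{coro}
Let $K$ be simple of rank at least $2$, and let $\mathbb G$ be a compact quantum
group monoidally equivalent to $K_q$ and not of Kac type. Then for some
$J\neq\Pi$, the equivalence extends to an equivalence between $K_{q,J}$ and a
closed quantum subgroup of $\mathbb G$. If $q$ is not exceptional, the Kac case
does not occur, and $J$ can be chosen to consist of pairwise orthogonal roots.
$\square$
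\end{coro}

In type $A$ it is enough to know the fusion rules. Let $\mathbb G$ be a compact
quantum group with the fusion rules of $SU(n)$. Let $E$ be its fundamental
representation, on whose dimension nothing is assumed. By the theorem of Kazhdan
and Wenzl \cite{KW}, in its unitary form \cite{Jo}, $\Rep\,\mathbb G$ is a twist
of $\Rep\,SU_q(n)$ by a $3$-cocycle on $\Z/n$, where $0<q\leq1$ is determined by
$\dim_qE=[n]$. We assume that $q<1$. Let $\Lambda^kE$ be the representations
corresponding to the exterior powers, and let $A$ be the projection of
$E\otimes E$ onto $\Lambda^2E$. The Hecke symmetry of $\mathbb G$ is
$R=q^{-1}-[2]A$.

\begin{coro}
There are integers $n_i\geq1$ with sum $n$, and an orthogonal decomposition
$E=E_1\oplus\cdots\oplus E_m$, with the following properties.

\noindent
a) For $i<j$, $R$ preserves $(E_i\otimes E_j)\oplus(E_j\otimes E_i)$, where it
has the form
$$\left(\begin{array}{cc}0&U_{ij}^*\\U_{ij}&q^{-1}-q\end{array}\right)$$
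for a unitary $U_{ij}:E_i\otimes E_j\to E_j\otimes E_i$.

\noindent
b) $R$ preserves $E_i\otimes E_i$. If $n_i=2$, then $A$ has rank one on this
space, and $2\leq\dim E_i\leq[2]$. If $n_i\neq2$, then $\dim E_i=[n_i]$.

\noindent
c) If none of $[3],\ldots,[n]$ is an integer, then all $n_i\leq2$, and
$$\sum_k(\dim\Lambda^kE)\,t^k=\prod_{n_i=1}(1+t)\,
\prod_{n_i=2}\big(1+(\dim E_i)\,t+t^2\big).$$
\end{coro}

\noindent
\textbf{Proof}. The cocycle becomes a coboundary on $\Z$. So restriction to
$SU_q(n)$ defines a unitary tensor functor from $\Rep\,U_q(n)$ to
$\Rep\,\mathbb G$, and we obtain a unitary fibre functor on $\Rep\,U_q(n)$. It
sends $\C^n$ to $E$ and $\sigma$ to $R$. It is induced from a cuspidal functor
$F'$ on a Levi subgroup $U_q(n_1)\times\cdots\times U_q(n_m)$, and we put
$E_i=F'(\C^{n_i})$.

The braiding of $\C^n$ has the block form in a), with the flips in place of the
$U_{ij}$. These flips are unitary intertwiners for the Levi subgroup, so we get
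a) by applying $F'$. If $n_i=2$, the exterior square of $\C^{n_i}$ is invertible
while $\C^{n_i}$ is not, and $F'$ does not increase dimensions. If $n_i\neq2$,
Theorem 1.1 a) applies to $\C^{n_i}$. This proves b). Assertion c) follows by
restricting the exterior powers to the Levi subgroup. $\square$

\bigskip

Thus, in the situation of c), $R$ is glued from lines and from the Hecke
symmetries of bilinear forms. We have not attempted to list the possible
unitaries $U_{ij}$. For $n=3$ the whole functor is described by one on
$\Rep\,U_q(2)$, and these were determined by Mrozinski \cite{Mr}.

\begin{coro}
Let $0<q<1$. The unitary fibre functors on $\Rep\,SU_q(3)$ which are not of Kac
type are exactly those which factor through one of the two Levi subgroups
$U_q(2)$. There is one sending $\C^3$ to a space of dimension $N$ if and only if
$3\leq N\leq1+q+q^{-1}$.
\end{coro}

\noindent
\textbf{Proof}. The first assertion is Theorem 1.1 b). The bounds follow, since
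$\C^3$ restricts to the sum of a character and of a module of quantum dimension
$[2]$. Conversely, as in the previous proof, $\Rep\,U_q(2)$ has a unitary tensor
functor to the twist $\Rep\,SU_{-q}(2)$ of $\Rep\,SU_q(2)$. By \cite{BDV}, the
category $\Rep\,SU_{-q}(2)$ has unitary fibre functors of every integral
dimension between $2$ and $[2]$. $\square$

\section{Fibre functors from equiangular lines}

It remains to prove Theorem 1.2. We use Kuperberg's presentation of
$\Rep\,SU_q(3)$ \cite{Ku1}. Up to direct sums and summands, this pivotal category
is generated by an object $V$ and by two mutually adjoint, rotation invariant,
trivalent vertices. Write the first vertex as
$[2]^{1/2}\iota:\bar V\to V\otimes V$, and put
$$B=(\iota^*\otimes1)(1\otimes\iota):V\otimes\bar V\longrightarrow
\bar V\otimes V.$$
If $\Omega:1\to V\otimes\bar V$ denotes the cup, the defining relations say that
both circles have the value $[3]$, and that
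\begin{equation}\label{spider}
\iota^*\iota=1\ ,\qquad[2]^2\,B^*B=1+\Omega\Omega^*.
\end{equation}
(We have changed the sign of one of Kuperberg's vertices, so that the bigon is
positive.)

Assume that $[2]^2=N+1$, that is $[3]=N$. Take $V=\ell^2(\Z/N)$, with the usual
duality of Hilbert spaces, so that $\Omega=\sum_xe_x\otimes\bar e_x$. To obtain a
unitary fibre functor, it is then enough to find a function $w(x,y,z)$, invariant
under cyclic permutations, such that the map
$\iota(\bar e_x)=\sum_{y,z}w(x,y,z)\,e_y\otimes e_z$ satisfies (\ref{spider}).

\begin{prop}
Let $N$ and $k$ be as in Theorem 1.2, and let $\psi$ be a unit vector with
$\psi(kt)=\psi(t)$ for all $t$. The function
$$w(x,y,z)=\delta_{x+y+z,0}\ \psi(x+ky+k^2z)$$
is invariant under cyclic permutations. It satisfies (\ref{spider}) if and only
if $\psi$ is a SIC fiducial vector.
\end{prop}

\noindent
\textbf{Proof}. We have $k^3=1$, so a cyclic permutation multiplies the argument
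of $\psi$ by a power of $k$. This gives the invariance. Since
$(1-k)(1-k^2)=3$, the elements $1-k$, $1-k^2$ and $k-k^2$ are units of $\Z/N$.
The vectors $\iota(\bar e_x)$ have disjoint supports, and
$$\|\iota(\bar e_x)\|^2=\sum_y|\psi((1-k^2)x+(k-k^2)y)|^2=1.$$
So the first relation always holds.

The coefficient of $\bar e_r\otimes e_z$ in $B(e_x\otimes\bar e_s)$ is
$\sum_y\overline{w(r,x,y)}\,w(z,s,y)$. It vanishes unless $x-s=z-r$. Hence $B$ is
the direct sum of $N$ blocks $B_m$, indexed by $m=x-s=z-r$. In the sum only
$y=-r-x$ contributes, and the two arguments of $\psi$ differ by $(1-k)m$.
Therefore
$$B_m(r,x)=f_{(1-k)m}\big((1-k^2)r+(k-k^2)x\big)\ ,\quad\text{where}\quad
f_m(t)=\overline{\psi(t)}\,\psi(t+m).$$
Up to permutations of its rows and columns, $B_m$ is a circulant matrix. So the
singular values of $B$ are the $N^2$ numbers
$|\sum_tf_m(t)e^{2\pi ijt/N}|$. The one with $(m,j)=(0,0)$ is equal to $1$, and
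it corresponds to the vector $\Omega$, on which both sides of the second relation
take the value $N+1$. This relation therefore holds exactly when all the other
singular values are equal to $(N+1)^{-1/2}$. $\square$

\bigskip

The following vector is due to Appleby \cite{Ap}. We include the verification.

\begin{lemm}
Let $r=(2+2\sqrt2)^{1/2}$, and let $\zeta$ be a complex number of modulus one
with $\zeta+\bar\zeta=-r/\sqrt2$. Then
$$\psi=(r^2+6)^{-1/2}\,(r,\zeta,\zeta,\bar\zeta,\zeta,\bar\zeta,\bar\zeta)$$
is a SIC fiducial vector in $\ell^2(\Z/7)$, with $\psi(2t)=\psi(t)$.
\end{lemm}

\noindent
\textbf{Proof}. The symmetry is clear. We drop the normalizing factor. Since
$(r^2+6)^2=8(9+4\sqrt2)$, we must show that the relevant Fourier coefficients of
the $f_m$ have squared modulus $9+4\sqrt2$. For $m=0$ and $j\neq0$ they are equal
to $r^2-1=1+2\sqrt2$, as required. Using the symmetries $m\mapsto2m$ and
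$m\mapsto-m$, we are left with
$$f_1=(r\zeta,\,1,\,\bar\zeta^2,\,\zeta^2,\,\bar\zeta^2,\,1,\,r\zeta).$$
Put $c_l=\zeta^l+\bar\zeta^l$. Then $rc_1=-2-\sqrt2$, $c_2=\sqrt2-1$, $rc_3=2$
and $c_4=1-2\sqrt2$. The autocorrelation
$a(l)=\sum_tf_1(t)\overline{f_1(t+l)}$ is given by
$a(0)=2r^2+5=9+4\sqrt2$ and
$$a(\pm1)=r^2+rc_1+c_2+c_4=0\ ,\qquad a(\pm2)=a(\pm3)=1+rc_1+c_2+rc_3=0.$$
Its Fourier transform is the constant $9+4\sqrt2$, which proves the lemma.
$\square$

\bigskip

\noindent
\textbf{Proof of Theorem 1.2}. Proposition 7.1 provides a unitary fibre functor,
and hence a compact quantum group $\mathbb G$ monoidally equivalent to
$SU_q(3)$. Its fundamental representation has dimension $N$ and quantum dimension
$[3]=N$, so $\mathbb G$ is of Kac type. By Arano's theorem \cite{Ar}, the dual of
$SU_q(3)$ has central property (T). This property is invariant under monoidal
equivalence, and in the Kac case it is equivalent to property (T) \cite{Ar,PV}.
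The last assertion is Lemma 7.2, with $k=2$. $\square$

\bigskip

By Theorem 1.1 b) these functors are cuspidal. Zauner's conjecture \cite{Za,Ap}
predicts that the assumption of Theorem 1.2 holds for every prime
$N\equiv1\pmod3$; we have only verified it for $N=7$. Let us finally observe that
$\mathbb Q(q^2)=\mathbb Q(\sqrt{(N-3)(N+1)})$ is the real quadratic field that
appears in the arithmetic of the known fiducial vectors \cite{AYZ}.

\end{document}
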